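\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{l}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Wh}{\operatorname{Wh}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\vd}{\operatorname{v}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\fp}{\mathfrak p}
\newcommand{\mult}{\mathbf m}

\begin{document}
\title[Modular branching multiplicities]{Multiplicity one and quotient branching for $\ell$-modular representations of general linear groups}
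\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $F$ be a non-archimedean local field with residue field $\mathbb F_q$. We study $\Hom_{\GL_n(F)}(\pi,\pi')$ for irreducible smooth representations $\pi$ of $\GL_{n+1}(F)$ and $\pi'$ of $\GL_n(F)$ over an algebraically closed field of any characteristic $\ell\nmid q$. We prove that its dimension is a product of factors indexed by cuspidal lines. A line with more than one element contributes at most one, and a line with one element contributes a number given exactly by Bernstein--Zelevinsky derivatives. In particular, the multiplicity one theorem of Aizenbud--Gourevitch--Rallis--Schiffmann holds modulo $\ell$ if and only if $\ell$ does not divide $|\GL_n(\mathbb F_q)|$. We obtain closed formulas for all generic pairs, and for all pairs when $q\equiv1 \bmod \ell$ and $\ell>n+1$.
\end{abstract}
\maketitle
\tableofcontents

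\section{Introduction}
Let $F$ be a non-archimedean local field with residue field $\mathbb F_q$ of characteristic $p$. Put $G_n=\GL_n(F)$ and $\nu=|\det|_F$, and embed $G_n$ in $G_{n+1}$ by $g\mapsto\mathrm{diag}(g,1)$. The quotient branching problem asks for
\[
\dim\Hom_{G_n}(\pi,\pi'),
\]
where $\pi$ and $\pi'$ are irreducible smooth representations of $G_{n+1}$ and $G_n$. For complex representations this number is at most one, by \cite{AGRS} (and \cite{AAG} if $F$ has positive characteristic). Chan \cite{Ch3} determined when it equals one. Pattanayak \cite{Pat} turned Chan's criterion into an algorithm and made it explicit for unitary representations.

In this article the coefficients lie in an algebraically closed field $R$ of characteristic $\ell\ne p$, as they do in the study of congruences between periods. Here the first step of the theory already fails. S\'echerre and Venketasubramanian \cite{SV} treated the case where $\pi'$ is trivial. They classified the $\pi$ that occur when $q\ne1$ in $R$, and found multiplicity two when $q=1$ in $R$. Kurinczuk and Matringe \cite{KM} developed Rankin--Selberg theory modulo $\ell$ for representations of Whittaker type. To our knowledge, no substitute for the multiplicity one theorem was known for general pairs. We give one, for all $F$, $n$, $\ell$ and all irreducible pairs.

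\subsection{Multiplicity one modulo $\ell$}
Assuming $q\neq1$ in $R$ does not restore multiplicity one.

\begin{example}
Let $\ell$ be an odd prime dividing $q+1$. Then $\nu^{-1/2}\times\nu^{1/2}$ has a cuspidal subquotient $\rho$, and $\nu\rho\cong\rho$. For every character $\chi$ of $F^\times$, the representation $\rho\times\chi$ of $G_3$ is irreducible. Corollary \ref{cor:generic} gives $\dim\Hom_{G_2}(\rho\times\chi,\nu^{1/2}\rho)=2$.
\end{example}

\begin{definition}
The \emph{line} of an irreducible cuspidal representation $\rho$ is the set $\{\nu^i\rho:i\in\mathbb Z\}$ of isomorphism classes. We call $\rho$ and its line \emph{stable} if $\nu\rho\cong\rho$.
\end{definition}

The \emph{cuspidal support} of an irreducible $\pi$ is the multiset of cuspidal $\rho_i$ such that $\pi$ is a quotient of $\rho_1\times\dots\times\rho_k$ for some ordering. It can differ from the supercuspidal support, and the difference matters below.

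\begin{theorem}[Multiplicity one]\label{thm:one}
If the cuspidal supports of $\nu^{1/2}\pi$ and $\pi'$ have no stable representation in common, then $\dim\Hom_{G_n}(\pi,\pi')\le1$.
\end{theorem}

For instance, if $q\ne1$ in $R$, the bound holds as soon as one of $\pi,\pi'$ has a non-zero Iwahori-fixed vector. For $\ell=0$ nothing is stable, and we obtain another proof of the complex theorem.

\begin{corollary}\label{cor:banal}
The bound $\dim\Hom_{G_n}(\pi,\pi')\le1$ holds for all irreducible $\pi,\pi'$ if and only if $|\GL_n(\mathbb F_q)|\neq0$ in $R$.
\end{corollary}

\subsection{The multiplicity formula}
An irreducible $\pi$ is a product $\prod_\Lambda\pi_\Lambda$ over lines, where $\pi_\Lambda$ is irreducible with cuspidal support in $\Lambda$. We write $\pi'=\prod_\Lambda\pi'_\Lambda$, where $\pi'_\Lambda$ has cuspidal support in the shifted line $\nu^{1/2}\Lambda$. In Definition \ref{def:m} we extend the branching multiplicity to a number $\mult(\sigma,\sigma')$ for irreducible representations of any two general linear groups. For a representation $\sigma$ of $G_a$, let $\sigma^{[r]}=\sigma^{(a-r)}$ be the Bernstein--Zelevinsky derivative which is a representation of $G_r$. It is zero if $r>a$. The corresponding left derivative is ${}^{[r]}\sigma=((\sigma^\vee)^{[r]})^\vee$.

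\begin{theorem}[Multiplicity formula]\label{thm:main}
Let $\pi$ and $\pi'$ be irreducible representations of $G_{n+1}$ and $G_n$.
\begin{enumerate}
\item[(A)] $\dim\Hom_{G_n}(\pi,\pi')=\prod_\Lambda\mult(\pi_\Lambda,\pi'_\Lambda)$.
\item[(B)] If $\Lambda$ is not stable, then $\mult(\pi_\Lambda,\pi'_\Lambda)\le1$.
\item[(C)] If $\Lambda$ is stable, then
\[
\mult(\pi_\Lambda,\pi'_\Lambda)=\sum_{r\ge0}\dim\Hom_{G_r}\bigl(\nu^{1/2}\pi_\Lambda^{[r]},{}^{[r]}\pi'_\Lambda\bigr).
\]
\end{enumerate}
\end{theorem}

Let $a_\rho(\pi)$ be the multiplicity of $\rho$ in the cuspidal support of $\pi$.

\begin{corollary}[Generic pairs]\label{cor:generic}
If $\pi$ and $\pi'$ are generic, then
\[
\dim\Hom_{G_n}(\pi,\pi')=\prod_{\rho\ \mathrm{stable}}\Bigl(1+\min\bigl(a_\rho(\nu^{1/2}\pi),a_\rho(\pi')\bigr)\Bigr).
\]
In particular, the multiplicities are unbounded as $n$ varies, for every prime $\ell\neq p$.
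\end{corollary}

For $\rho$ stable and $a<\ell$, the irreducible representations with cuspidal support $a$ copies of $\rho$ are indexed by the partitions $\lambda$ of $a$. We denote them by $\pi(\rho,\lambda)$, with $\pi(\rho,(1^a))$ generic (Section \ref{sec:examples}).

\begin{corollary}\label{cor:part}
If $\rho$ is stable and $|\lambda|,|\lambda'|<\ell$, then $\mult\bigl(\pi(\rho,\lambda),\pi(\nu^{1/2}\rho,\lambda')\bigr)$ is the number of partitions $\alpha$ such that $\lambda/\alpha$ and $\lambda'/\alpha$ are both vertical strips. With Theorem \ref{thm:main}(A), this gives the multiplicity of every irreducible pair when $q\equiv1\bmod\ell$ and $\ell>n+1$.
\end{corollary}

This rule has the same form as Thoma's rule \cite{Th} for complex representations of finite general linear groups. For non-generic pairs on a non-stable line, we do not decide which of the values $0$ and $1$ occurs. In characteristic zero that is the subject of \cite{Ch3,Pat}.

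\subsection{Idea of the proof}
The main point is (B). Chan's proof of multiplicity one for complex standard modules \cite{Ch2}, like the reductions in \cite{Ch3,Pat}, starts from an extreme element of the cuspidal support. Modulo $\ell$ a line is a cycle, and there may be no extreme element.

We work instead with the universal families of induced representations on a line. Their branching module turns out to be an explicit ideal in a ring of Laurent polynomials, on which two affine Hecke algebras act (Section \ref{sec:universal}). We show that the cosocle of this ideal is multiplicity free (Section \ref{sec:hecke}). The induction removes the largest symmetrizer that acts non-trivially, and needs no order on the line. It is modelled on Zelevinsky's highest derivative and on the method of Grojnowski--Vazirani \cite{GV}. For (C), we construct one functional for each element of a basis of the right-hand side, using zeta integrals that have no poles on a stable line. For representations of Whittaker type, the absence of poles is due to \cite{KM}.

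\section{Notations and preliminaries}
Representations are smooth, with coefficients in $R$. We fix $q^{1/2}\in R$, a non-trivial character $\psi:F\to R^\times$, and $R$-valued invariant measures. Open pro-$p$ subgroups have non-zero volume. Parabolic induction $\times$ and the Jacquet functors $r_{a,c}$ are normalized and refer to upper block triangular subgroups $P_{a,c}$. A representation of $G_a$ has \emph{degree} $a$. We put $\vd(g)=\mathrm{val}(\det g)$. We write $Z_H$ for coinvariants and $H_i(H,Z)$ for their derived functors. Frobenius reciprocity reads
\begin{equation}\label{eq:frob}
((\delta\times\sigma)\otimes Z)_{G_{a+c}}\cong(\delta\otimes\sigma\otimes r_{a,c}Z)_{G_a\times G_c}.
\end{equation}
We also use \emph{families}, that is, representations on flat modules over a commutative $R$-algebra $A$. Tensor products are then taken over $A$, after extending scalars.

\subsection{Modular representations}\label{sec:modular}
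The geometric lemma, derivatives, the Leibniz rule and the uniqueness of Whittaker functionals are available over $R$ \cite{BZ,Vig}. We use the following results of \cite[\S\S2, 4--6]{MS1}. The cuspidal support is well defined, and may be defined by subrepresentations instead of quotients. A product of irreducible representations with cuspidal supports in distinct lines is irreducible, and every irreducible representation is uniquely such a product. If $\rho$ is stable, then $\rho^{\times j}$ has a cuspidal subquotient if and only if $j$ is a power of $\ell$, and this subquotient is the unique generic one.

\subsection{Universal families}\label{sec:families}
Let $\rho$ be irreducible cuspidal of degree $d$, and let $\rho_0$ be an irreducible summand of its restriction to $G_d^0=\ker\vd$. The stabilizer of $\rho_0$ is $\widetilde G=\vd^{-1}(f\mathbb Z)$ for some $f\mid d$, and $\rho$ is induced from an extension $\tilde\rho$ of $\rho_0$ to $\widetilde G$. Put
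\[
u=q^{f/2},\qquad t=u^2.
\]
Then $\rho$ is stable if and only if $t=1$. Define families over $R[z^{\pm1}]$ and $R[w^{\pm1}]$ by
\[
\Pi=\mathrm{ind}_{\widetilde G}^{G_d}(\tilde\rho\otimes z^{\vd/f}),\qquad
\Pi'=\mathrm{ind}_{\widetilde G}^{G_d}(\tilde\rho^\vee\otimes w^{-\vd/f}).
\]
As a representation, $\Pi$ is compactly induced from $\rho_0$, and every unramified twist of $\rho$ is a quotient of it. Mackey's formula gives
\begin{equation}\label{eq:pair}
(\Pi\otimes\Pi'\otimes\nu^{1/2})_{G_d}\cong\frac{R[z^{\pm1},w^{\pm1}]}{(z-uw)},\qquad
(\Pi\otimes\Pi'\otimes\nu^{-1/2})_{G_d}\cong\frac{R[z^{\pm1},w^{\pm1}]}{(w-uz)}.
\end{equation}
We need three known facts. The first two come from the theory of types \cite{Vig,MS2,Bl}; see also \cite[\S4]{MS1}. The third is \cite{Dat}.
\begin{enumerate}
\item[(F1)] $H_n=\End(\Pi^{\times n})$ is the affine Hecke algebra of $\GL_n$ with a parameter $t_0\in\{t,t^{-1}\}$. Its Bernstein generators are the variables $z_i^{\pm1}$ of the factors and elements $S_i$ induced from one endomorphism of $\Pi\times\Pi$, with $(S_i-t_0)(S_i+1)=0$ and $S_iz_iS_i=t_0z_{i+1}$. Every simple right $H_n$-module is $\Hom(\Pi^{\times n},\pi)$ for an irreducible $\pi$.
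\item[(F2)] If $t\ne1$, then $\rho_0$ and $\rho_0^\vee$ are projective, hence also injective. (The finite cuspidal representation in the type of $\rho$ then has defect zero.)
\item[(F3)] Parabolic induction is left adjoint to the opposite Jacquet functor, the unit being the inclusion of the open Bruhat cell. In particular, it preserves projectives.
\end{enumerate}
Let $s_i$ exchange $z_i$ and $z_{i+1}$. The element $\varphi_i=(z_i-z_{i+1})S_i+(t_0-1)z_{i+1}$ of $H_n$ satisfies
\begin{equation}\label{eq:phi}
\varphi_i\,g=s_i(g)\,\varphi_i\quad(g\text{ a Laurent polynomial}),\qquad \varphi_i^2=(z_i-t_0z_{i+1})(z_{i+1}-t_0z_i).
\end{equation}

\subsection{The Rankin--Selberg pairing}\label{sec:RS}
Let $\omega_N$ be the Schwartz space $\mathcal S(F^N)$ of column vectors, with $(g\Phi)(v)=\nu(g)^{-1/2}\Phi(g^{-1}v)$. Fourier transform identifies it with the \emph{row model}, where $(g\Phi)(x)=\nu(g)^{1/2}\Phi(xg)$. For $\pi,\pi'$ of degree $N$, put
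\[
\cT(\pi,\pi')=(\pi\otimes\pi'\otimes\omega_N)_{G_N}.
\]
This is symmetric in $\pi,\pi'$ and right exact in each.

Filter the row model by the functions vanishing at $0$, and then use the Bernstein--Zelevinsky filtration for the mirabolic subgroup, as in \cite{JPSS,CPS}. This gives a natural filtration of $\cT(\pi,\pi')$ whose successive quotients, from bottom to top, are quotients of
\begin{equation}\label{eq:BZ}
B_r(\pi,\pi')=(\pi^{[r]}\otimes\pi'^{[r]}\otimes\nu^{1/2})_{G_r},\qquad r=0,\dots,N.
\end{equation}
Derivatives of $\pi$ and $\pi'$ are taken with $\psi$ and $\psi^{-1}$. The top quotient is exactly $B_N$. Writing $\Wh(\pi)=\pi^{[0]}$, the bottom step is a map $\epsilon:\Wh(\pi)\otimes\Wh(\pi')\to\cT(\pi,\pi')$.

Let $U_N$ be the upper unitriangular group, $\mathbf e=(0,\dots,0,1)$, and $W_v(g)$ the image of $gv$ in $\Wh(\pi)$. The \emph{zeta series} is
\[
\zeta(v,v',\Phi)=\int_{U_N\backslash G_N}W_v(g)\otimes W_{v'}(g)\,\Phi(\mathbf eg)\,\nu(g)^{1/2}X^{\vd(g)}\,dg\ \in\ (\Wh(\pi)\otimes\Wh(\pi'))((X)).
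\]
Each coefficient is a finite sum. Let $\pi_X$ be the family $\pi\otimes X^{\vd}$ over $R[X^{\pm1}]$. Then $\zeta$ is a linear map on $\cT(\pi_X,\pi')$, and $\zeta\circ\epsilon$ is the natural inclusion for suitable measures.

\subsection{Auxiliary characters}\label{sec:aux}
Each argument below involves finitely many cuspidal representations up to unramified twist. \emph{Auxiliary characters} are characters of $F^\times$ with pairwise distinct conductors, larger than $1$ and than the conductors of the central characters of those representations. The letters $\kappa,\kappa'$ denote parabolic products of auxiliary characters, none used twice. We use them to adjust degrees, as cuspidal representations are used in \cite{GGP,Ch1}.

Let $O^1$ be the pro-$p$ group of principal units of $F$. A central character in which some auxiliary character occurs is non-trivial on $O^1$.

Let $\chi$ be auxiliary, and let $\sigma$ be a product of irreducible representations and families $\Pi,\Pi'$ not involving $\chi$. The action of $O^1\subset G_1$ splits off $\sigma\boxtimes\chi$ from the Jacquet modules of $\chi\times\sigma$ and $\sigma\times\chi$. This gives $\End(\sigma\times\chi)=\End(\sigma)$ and a natural map $\chi\times\sigma\to\sigma\times\chi$. The map is bijective for irreducible $\sigma$, hence for $\sigma$ of finite length, hence for families by Nakayama's lemma. So auxiliary characters can be moved freely in a product.

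\section{Products and reduction to one line}\label{sec:product}
Let $\delta,\delta'$ have degree $a$, let $\sigma,\sigma'$ have degree $c$, and put $V=F^{a+c}$. The space $(\delta\times\sigma)\otimes(\sigma'\times\delta')$ consists of the sections of an equivariant sheaf on the pairs $(Y,Y')$ of subspaces of $V$ of dimensions $a$ and $c$. Here $\delta,\sigma,\sigma',\delta'$ are attached to $Y$, $V/Y$, $Y'$, $V/Y'$. The orbits are indexed by $j=\dim Y\cap Y'$. The open orbit $j=0$ has stabilizer $G_a\times G_c$, on which $\omega_{a+c}$ is $\omega_a\boxtimes\omega_c$. Extension by zero therefore defines a natural map
\[
\mu:\cT(\delta,\delta')\otimes\cT(\sigma,\sigma')\longrightarrow\cT(\delta\times\sigma,\sigma'\times\delta').
\]
It is associative up to a non-zero scalar, since both triple products come from the open orbit on pairs of flags.

The automorphism $g\mapsto w_0\,{}^tg^{-1}w_0$, with $w_0$ the long Weyl element, reverses products and preserves $\omega_N$ up to isomorphism. Combined with the exchange of the two arguments of $\cT$, it exchanges the roles of $(\delta,\sigma)$ and $(\delta',\sigma')$. We call this the \emph{mirror symmetry}.

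For $1\le j\le\min(a,c)$, consider the following representations of the diagonal $G_j$:
\[
C_j=r_{j,a-j}(\delta)\otimes r_{j,c-j}(\sigma')\otimes\nu^{1/2},\qquad
C^j=r_{c-j,j}(\sigma)\otimes r_{a-j,j}(\delta')\otimes\nu^{-1/2}.
\]

\begin{lemma}\label{lem:boundary}
\begin{enumerate}
\item[(i)] If all $C_j$ and $C^j$ have zero $G_j$-coinvariants, then $\mu$ is surjective.
\item[(ii)] Suppose we have families over $A$, and all $C_j,C^j$ have finite filtrations such that on each successive quotient some central element of $G_j$ acts by a scalar $\xi\in A$. Let $s$ be the product of the elements $\xi-1$. Then a power of $s$ kills the kernel and the cokernel of $\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $(Y,Y')$ in the orbit $j\ge1$, with stabilizer $Q$, and put $V_0=Y\cap Y'$ and $V^0=Y+Y'$. By Shapiro's lemma, the orbit contributes the $Q$-homology of the fibre tensored with $\mathcal S(V)$ and a modulus character. The normal subgroup $U=1+\Hom(V/V^0,V_0)$ acts trivially on the fibre, and taking $U$-coinvariants is exact. It fixes $V^0$ pointwise, and its other orbits in $V$ are cosets of $V_0$. So integration along $V_0$ gives an exact sequence
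\begin{equation}\label{eq:K}
0\to\mathcal K\to\mathcal S(V)_U\to\mathcal S(V/V_0)\to0,
\end{equation}
and restriction embeds $\mathcal K$ in $\mathcal S(V^0)$.

Let $Q_0$ be the normal subgroup of $Q$ acting trivially on $V/V_0$. It is an extension of $\GL(V_0)$ by a unipotent group. It acts trivially on $\sigma\otimes\delta'$, and by $\nu^{1/2}$ on the quotient $\mathcal S(V/V_0)$ of $\omega_{a+c}$. Its unipotent radical maps onto $\Hom(Y/V_0,V_0)\times\Hom(Y'/V_0,V_0)$. The modulus characters cancel as in the geometric lemma. Hence the $Q_0$-homology of the term with $\mathcal S(V/V_0)$ is $H_*(G_j,C_j)\otimes\sigma\otimes\delta'\otimes\mathcal S(V/V_0)$.

In the same way, the normal subgroup of $Q$ acting trivially on $V^0$ has homology $H_*(G_j,C^j)\otimes\delta\otimes\sigma'\otimes\mathcal K$ on the term with $\mathcal K$. This proves (i). Central elements act trivially on homology, so (ii) follows from the Hochschild--Serre spectral sequence.
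\end{proof}

\begin{lemma}\label{lem:corank}
Let $\sigma,\pi$ have degrees $n,n+1$, and let $\chi$ be an auxiliary character not involved in them. Then $\cT(\chi\times\sigma,\pi)\cong(\sigma\otimes\pi)_{G_n}$, naturally in $\sigma$ and $\pi$.
\end{lemma}

\begin{proof}
By \eqref{eq:frob}, the left side is $(\chi\otimes\sigma\otimes r_{1,n}(\pi\otimes\omega_{n+1}))_{G_1\times G_n}$. In the row model, separate the rows with $x_1=0$ from the others. Taking coinvariants under $O^1\subset G_1$ is exact, and it kills the part with $x_1=0$ by the choice of $\chi$. The other rows form one $P_{1,n}$-orbit, with stabilizer $\mathrm{diag}(1,G_n)$. Its contribution is $(\sigma\otimes\pi)_{G_n}$, because the square root of the modulus character of $P_{1,n}$ restricts to $\nu^{-1/2}$ on this stabilizer.
\end{proof}

Consequently $\cT(\sigma\times\kappa,\kappa'\times\sigma')$ is unchanged when one auxiliary character is replaced by another. It is also unchanged when one is added to each side, by Lemma \ref{lem:boundary}(ii) and $\cT(\chi,\chi')\cong R$. These isomorphisms are natural in $\sigma,\sigma'$.

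\begin{definition}\label{def:m}
For irreducible $\sigma,\sigma'$ of any degrees, put $\mult(\sigma,\sigma')=\dim\cT(\sigma\times\kappa,\kappa'\times\sigma'^\vee)$, where $\kappa,\kappa'$ make the two degrees equal.
\end{definition}

This number is finite by \eqref{eq:BZ}. For degrees $n+1$ and $n$ it is $\dim\Hom_{G_n}(\sigma,\sigma')$, by Lemma \ref{lem:corank}.

\begin{proof}[Proof of Theorem \ref{thm:main}(A)]
Fix $\Lambda$. Let $(\delta,\delta')$ be $(\pi_\Lambda,\pi'^\vee_\Lambda)$, and let $(\sigma,\sigma')$ be the pair formed by the remaining factors, each pair being completed by auxiliary characters. By induction on the number of lines, it suffices to show that $\mu$ is bijective.

Each of the four representations is a quotient of the product of its cuspidal support. Apply the geometric lemma and \eqref{eq:frob} to these products. If $C_j$ had non-zero coinvariants, there would be $\rho$ in the cuspidal support of $\delta$ and $\rho'$ in that of $\sigma'$ with $\nu^{1/2}\rho\cong\rho'^\vee$. This is excluded. The same argument applies to $C^j$, since $\nu^{-1/2}\rho$ and $\nu^{1/2}\rho$ lie on one line. So $\mu$ is surjective.

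Now replace $\delta,\delta'$ by $\delta_X,\delta'_{X^{-1}}$. The source of the new product $\mu_X$ is the free module $\cT(\delta,\delta')\otimes\cT(\sigma,\sigma')\otimes R[X^{\pm1}]$. By Lemma \ref{lem:boundary}(ii), applied to a central uniformizer, a non-zero polynomial kills the kernel and the cokernel $C$ of $\mu_X$. Thus $\mu_X$ is injective. Since $C/(X-1)C=\operatorname{coker}\mu=0$, the element $X-1$ acts invertibly on $C$. Specializing at $X=1$ shows that $\mu$ is bijective.
\end{proof}

\section{A multiplicity one theorem for affine Hecke algebras}\label{sec:hecke}
This section is purely algebraic. Here $u\in R^\times$ is arbitrary and $t=u^2$.

\subsection{Symmetrizers}
Put $\partial_i=(z_i-z_{i+1})^{-1}(1-s_i)$. Let $\cH_n$ be the algebra of operators on $R[z_1^{\pm1},\dots,z_n^{\pm1}]$ generated by the $z_i^{\pm1}$ and by
\[
T_i=(z_i-tz_{i+1})\partial_i-1.
\]
This is the affine Hecke algebra with parameter $t$ in its faithful polynomial representation. Let $\Sym_k$ be the ring of symmetric Laurent polynomials in $z_1,\dots,z_k$. The ring $\Sym_n$ is central in $\cH_n$, and simple $\cH_n$-modules are finite dimensional. Let $\cH_{>k}\cong\cH_{n-k}$ be the subalgebra belonging to $z_{k+1},\dots,z_n$. The Bernstein basis and relations give
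\begin{equation}\label{eq:mackey}
\cH_{>k}=R[z_{k+1}^{\pm1}]\,\cH_{>k+1}+\cH_{>k+1}T_{k+1}\cH_{>k+1},
\end{equation}
where the last term is absent if $k+1=n$. Define
\[
c_0=1,\qquad c_{k+1}=1+c_kT_{k+1},\qquad e_k=c_{k-1}\cdots c_0=\sum_{x\in\mathfrak S_k}T_x,\qquad D_k=\prod_{i<j\le k}(z_i-tz_j),
\]
with $e_0=1$. Note that $e_{k+1}\in e_k\cH_n$. We have the classical formula $e_k=D_k\,\partial_{w_0}$, where $\partial_{w_0}$ is the divided difference of the longest element of $\mathfrak S_k$. Indeed, both sides are right divisible by every $\partial_i$ with $i<k$, and they have the same coefficient of $w_0$. It follows that, for $h$ symmetric in $z_1,\dots,z_k$,
\begin{equation}\label{eq:c}
c_k(D_kh)=D_{k+1}\nabla h,\qquad \nabla h=\partial_1\cdots\partial_kh=\sum_{r=1}^{k+1}\frac{h^{(r)}}{\prod_{i\le k+1,\,i\ne r}(z_i-z_r)}.
\end{equation}
Here $h^{(r)}$ is $h$ with $z_r$ and $z_{k+1}$ exchanged. The result $\nabla h$ is symmetric in $z_1,\dots,z_{k+1}$.

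\begin{lemma}\label{lem:highest}
Let $L$ be a simple $\cH_n$-module, and let $a\le n$ be maximal with $e_aL\ne0$. Let $M\subset e_jL$ be a non-zero $\cH_{>j}$-submodule, and suppose that $j=n$ or $c_jM=0$. Then $j=a$ and $M=e_aL$. In particular, $e_aL$ is a simple $\cH_{>a}$-module.
\end{lemma}

\begin{proof}
Put $M_k=\cH_{>k}M\subset e_kL$ for $k\le j$, and $M_{j+1}=0$. We prove $c_kM_k\subset M_{k+1}$ by descending induction on $k$. For $k=j<n$ this is the hypothesis. For $k<j$, \eqref{eq:mackey} gives
\[
M_k=R[z_{k+1}^{\pm1}]M_{k+1}+\cH_{>k+1}T_{k+1}M_{k+1}.
\]
By \eqref{eq:c}, $c_kR[z_{k+1}^{\pm1}]e_{k+1}\subset\Sym_{k+1}e_{k+1}$. The ring $\Sym_{k+1}$ preserves $M_{k+1}$, because it lies in the ring generated by $\Sym_n$ and $z_{k+2}^{\pm1},\dots,z_n^{\pm1}$. This treats the first term. For the second, $c_k$ commutes with $\cH_{>k+1}$, and
\[
c_kT_{k+1}M_{k+1}=(c_{k+1}-1)M_{k+1}\subset M_{k+2}+M_{k+1}=M_{k+1}.
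\]
Since $M_0=L$, we obtain $e_jL\subset M$, and $e_{j+1}L=0$ if $j<n$. Finally, every non-zero $\cH_{>a}$-submodule of $e_aL$ satisfies the hypothesis.
\end{proof}

\subsection{Branching ideals}
Let $\cA_{n,m}=R[z_1^{\pm1},\dots,z_n^{\pm1},w_1^{\pm1},\dots,w_m^{\pm1}]$. Primes denote the objects above for the variables $w$. For $g\in\cA_{a,b}$ and $h\in\cA_{n,m}$, define $g*h\in\cA_{a+n,b+m}$ by
\begin{equation}\label{eq:star}
g*h=g(z_{\le a};w_{\le b})\,h(z_{>a};w_{>b})\prod_{i\le a,\ j>b}(z_i-uw_j)\prod_{j\le b,\ i>a}(w_j-uz_i).
\end{equation}
This product is associative. It commutes with the Hecke operators acting on $g$ or on $h$, because the extra factor is symmetric in each group of variables. The product of two subspaces means the span of the products.

\begin{definition}\label{def:J}
Ideals $J_{n,m}\subset\cA_{n,m}$ $(n,m\ge0)$ are \emph{branching ideals} if the following hold, terms with a negative index being zero.
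\begin{enumerate}
\item[(J1)] $J_{n,m}$ is preserved by $\cH_n\otimes\cH'_m$.
\item[(J2)] $J_{n,m}=\cA_{n,m}$ for $n,m\le1$, and $J_{a,b}*J_{n,m}\subset J_{a+n,b+m}$.
\item[(J3)] $J_{n,m}=\cA_{1,0}*J_{n-1,m}+\cH'_m(\cA_{1,1}*J_{n-1,m-1})$ for $n\ge1$, and likewise with $z$ and $w$ exchanged.
\end{enumerate}
\end{definition}

Fix branching ideals. We omit the indices of $J$, $\cH$ and $\cH'$ when the context determines them. Put
\[
g_{a,b}=D_aD'_b,\qquad \cG_{a,b}=(\Sym_a\otimes\Sym'_b)\,g_{a,b}.
\]

\begin{lemma}\label{lem:step}
We have $\cG_{a,b}\subset e_aJ_{a,b}\cap e'_bJ_{a,b}$. Moreover, in $\cA_{n,m}$ with $a<n$ and $b\le m$,
\begin{equation}\label{eq:step}
c_a(\cG_{a,b}*J)\subset\cH'(\cG_{a+1,b}*J+\cG_{a+1,b+1}*J),
\end{equation}
and likewise with $z$ and $w$ exchanged.
\end{lemma}

\begin{proof}
By \eqref{eq:c}, $c_a(\cG_{a,b}*\cA_{1,0})\subset\cG_{a+1,b}$. Next put $z=z_{a+1}$, $w=w_{b+1}$ and
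\[
P_0=\prod_{i\le a}(z_i-uw),\qquad P=(z-uw)P_0,\qquad Q=\prod_{j\le b}(w_j-tw)=D'_{b+1}/D'_b.
\]
Since $t=u^2$, we have $\prod_{j\le b}(w_j-uz)=Q+(z-uw)C$ for some $C\in\Sym'_b[z,w]$. Let $h\in(\Sym_a\otimes\Sym'_b)[z^{\pm1},w^{\pm1}]$. Both $P$ and $Q$ are symmetric in $z_1,\dots,z_{a+1}$, so \eqref{eq:c} gives
\begin{equation}\label{eq:key}
c_a\bigl(h\cdot(g_{a,b}*1)\bigr)=\nabla(hP_0)\,g_{a+1,b+1}+\nabla(hC)\,P\,g_{a+1,b},
\end{equation}
where $1\in\cA_{1,1}$. The first term lies in $R[w^{\pm1}]\cG_{a+1,b+1}$, and the second in $\cG_{a+1,b}*\cA_{0,1}$. With (J2) and (J3), this proves \eqref{eq:step}.

We show $g_{a,b}\in e_aJ_{a,b}$ by induction on $a+b$. If $ab=0$, then $J_{a,b}=\cA_{a,b}$ by (J2), and the claim follows from $e_a=D_a\partial_{w_0}$. For the inductive step take $h=1$ in \eqref{eq:key}. Lagrange interpolation gives $\nabla P_0=1$. The left side and the last term lie in $e_{a+1}J$ by induction, hence so does $g_{a+1,b+1}$. The claim for $e'_b$ follows by symmetry.
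\end{proof}

\begin{theorem}\label{thm:hecke}
For all simple modules $L$ of $\cH_n$ and $L'$ of $\cH'_m$,
\[
\dim\Hom_{\cH_n\otimes\cH'_m}(J_{n,m},L\otimes L')\le1.
\]
\end{theorem}

\begin{proof}
We use induction on $n+m$, the case $n=m=0$ being clear. Let $a$ and $b$ be maximal with $e_aL\ne0$ and $e'_bL'\ne0$. Since $e_1=1$, we have $a+b>0$.

Let $\phi:J_{n,m}\to L\otimes L'$ be a non-zero, hence surjective, homomorphism. Put $M_{i,j}=\phi(\cG_{i,j}*J)$. By Lemma \ref{lem:step},
\[
M_{i,j}\subset(e_iL\otimes L')\cap(L\otimes e'_jL')=e_iL\otimes e'_jL'.
\]
Iterating \eqref{eq:step} from $\cG_{0,0}*J=J$ gives $e_aJ\subset\sum_j\cH'(\cG_{a,j}*J)$. Hence some $M_{a,j}$ is non-zero. Take $j$ maximal with this property. If $j<m$, the other version of \eqref{eq:step} gives
\[
c'_jM_{a,j}\subset\cH(M_{a,j+1}+M_{a+1,j+1})=0.
\]
Contract $M_{a,j}$ with a suitable linear form on $L$. This produces a non-zero $\cH'_{>j}$-submodule of $e'_jL'$ to which Lemma \ref{lem:highest} applies. Therefore $j=b$.

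By the same lemma, $e_aL\otimes e'_bL'$ is simple over $\cH_{>a}\otimes\cH'_{>b}$, so $\Sym_a\otimes\Sym'_b$ acts on it by scalars. Thus $\phi(g_{a,b}*J)=M_{a,b}\ne0$. We have shown that the linear map
\[
\Hom(J_{n,m},L\otimes L')\longrightarrow\Hom(J_{n-a,m-b},e_aL\otimes e'_bL'),\qquad\phi\longmapsto\phi(g_{a,b}*-),
\]
is injective. Its target has dimension at most one by induction.
\end{proof}

\section{The universal branching module}\label{sec:universal}
Fix $\rho$, and let $\Pi,\Pi',u,t$ be as in \S\ref{sec:families}. A \emph{datum of type $(n,m)$} is a pair $x=(I,I')$ of equal degree of the following form. The representation $I$ is a product of auxiliary characters and $n$ copies of $\Pi$, with variables $z_1,\dots,z_n$ from left to right. The representation $I'$ is a product of auxiliary characters and $m$ copies of $\Pi'$, with variables $w_1,\dots,w_m$ from right to left.

The space $\cT(x)=\cT(I,I')$ is a module over $\cA=\cA_{n,m}$ and over $H_n\otimes H'_m$, where $H'_m=\End(\Pi'^{\times m})$. By Section \ref{sec:product} it depends only on $(n,m)$, and we denote it by $\cB_{n,m}$. For $x=(\delta,\delta')$ and $y=(\sigma,\sigma')$, put $xy=(\delta\times\sigma,\sigma'\times\delta')$. Then $\mu$ maps $\cT(x)\otimes\cT(y)$ to $\cT(xy)$, and it is bijective over the fraction field of $\cA$ by Lemma \ref{lem:boundary}(ii). The mirror symmetry exchanges $z$ and $w$.

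\subsection{Local structure}
\begin{lemma}\label{lem:rankone}
The modules $\cB_{0,0}$, $\cB_{1,0}$ and $\cB_{0,1}$ are free of rank one. If $t\ne1$, so is $\cB_{1,1}$. If $t=1$, then $\cB_{1,1}\cong\cA\oplus\cA/(z-uw)$.
\end{lemma}

\begin{proof}
We have $\Pi^{[r]}=0$ for $0<r<d$. Exactly one conjugate of $\rho_0$ is $\psi$-generic, so $\Wh(\Pi)$ is free of rank one. The map $\epsilon$ is injective, by the zeta series and the isomorphism $\Pi_X\cong\Pi\otimes R[X^{\pm1}]$ of families over $R[X^{\pm1}]$. The first assertion now follows from \eqref{eq:BZ}. By \eqref{eq:pair} and the mirror symmetry, we also get two exact sequences
\[
0\to\cA\to\cB_{1,1}\to\cA/(z-uw)\to0,\qquad 0\to\cA\to\cB_{1,1}\to\cA/(w-uz)\to0.
\]
If $t\ne1$, the two quotients have disjoint supports. So $\cB_{1,1}$ is locally free of rank one, hence free.

If $t=1$, the two ideals coincide. The functionals $\Phi(0)$ and $\int\Phi$ give a surjection $\omega_d\to\nu^{1/2}\oplus\nu^{-1/2}$, so $\cB_{1,1}$ maps onto $(\cA/(z-uw))^2$. By the first sequence, $\cB_{1,1}$ has generators $b_0,b_1$ with one relation $(z-uw)b_1=hb_0$. Hence $z-uw$ divides $h$, and the sequence splits.
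\end{proof}

A \emph{matching} $\gamma$ is a bijection between a subset of $\{1,\dots,n\}$ and a subset of $\{1,\dots,m\}$. Let $\fp_\gamma\subset\cA$ be the prime ideal generated by the $z_i-uw_j$ with $(i,j)\in\gamma$.

\begin{lemma}\label{lem:local}
After localization at $\fp_\gamma$, the module $\cB_{n,m}$ is isomorphic to the scalar extension of $\bigotimes_{(i,j)\in\gamma}\cB_{1,1}(z_i,w_j)$.
\end{lemma}

\begin{proof}
By \eqref{eq:phi}, we may permute the factors of $I$ and of $I'$ after localizing. Add auxiliary characters, and write the datum as a product of data of type $(1,1)$ for the pairs in $\gamma$ and data of types $(1,0)$, $(0,1)$, $(0,0)$.

Apply Lemma \ref{lem:boundary}(ii) to the successive products, filtering $C_j$ and $C^j$ by the geometric lemma. If a piece involves an auxiliary character, an element of $O^1$ acts on it by a constant $\xi\neq1$. Otherwise a central uniformizer acts by a monomial $\xi$ which involves exactly one variable of the first datum. Modulo $\fp_\gamma$, that variable is algebraically independent of the variables of the other data. In both cases $\xi-1$ is a unit at $\fp_\gamma$.
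\end{proof}

\subsection{An exact sequence}
For the rest of this section, assume $t\ne1$.

\begin{proposition}\label{prop:exact}
Let $n\ge1$. There is an exact sequence
\[
\cB_{1,0}\otimes\cB_{n-1,m}\xrightarrow{\ \mu\ }\cB_{n,m}\longrightarrow\mathcal C\longrightarrow0,
\]
where $\mathcal C$ has a filtration with successive quotients
\begin{equation}\label{eq:pieces}
\cB_{n-1,m-1}\otimes_RR[z_1^{\pm1},w_j^{\pm1}]/(z_1-uw_j),\qquad1\le j\le m,
\end{equation}
the first factor being in the remaining variables. Moreover, $H'_m\cdot\mu(\cB_{1,1}\otimes\cB_{n-1,m-1})$ maps onto $\mathcal C$.
\end{proposition}

\begin{proof}
Write $I=\Pi\times\sigma$, of degree $N$. For $Z$ of degree $N$, put $E(Z)=(\nu^{1/2}\Pi\otimes r_{d,N-d}Z)_{G_d}$. Let $Y$ be the $d$-dimensional subspace fixed by $P_{d,N-d}$. By \eqref{eq:frob}, the integration map $\mathcal S(V)\to\mathcal S(V/Y)$ induces a surjection
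\[
\theta:\cT(\Pi\times\sigma,I')\longrightarrow\mathcal C:=\cT(\sigma,E(I')),
\]
which is natural in $I'$.

Write $I'=\sigma'\times\kappa$ with $\kappa$ of degree $d$, and follow the proof of Lemma \ref{lem:boundary} for $(\delta,\delta')=(\Pi,\kappa)$. The map $\theta\mu$ factors through $(\nu^{1/2}\Pi\otimes\kappa)_{G_d}=0$ in the first variable, so it vanishes. All $C^j$ have zero coinvariants, and $C_j=0$ for $j<d$ by cuspidality. Thus $\operatorname{coker}\mu$ is the contribution of the closed orbit $Y\subset Y'$, with $\mathcal S(V)$ replaced by $\mathcal S(V/Y)$. The projection onto this contribution factors through $\theta$. Hence $\operatorname{coker}\mu=\mathcal C$.

Now write $I'=\sigma''\times\Pi'$ with $\sigma''=\kappa'\times\Pi'^{\times(m-1)}$. The functor $E$ is exact by (F2). By the geometric lemma and \eqref{eq:pair}, $E(I')=\kappa'\times E(\Pi'^{\times m})$ has a filtration with $m$ successive quotients. The $j$-th is $I'$ with its $j$-th factor $\Pi'$ replaced by the coefficient module $R[z_1^{\pm1},w_j^{\pm1}]/(z_1-uw_j)$. Since $\Pi'^{\times(m-1)}$ is projective, this filtration splits as a filtration of representations. So $\cT(\sigma,-)$ preserves it, which gives \eqref{eq:pieces}. Also, $E(I')$ is a direct sum of copies of $\sigma''$.

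Let $\iota:\sigma''\to E(I')$ be given by the open cell and a generator of \eqref{eq:pair}. By (F2), $E$ is isomorphic to $\Hom_{G_d}(\Pi',r_{d,N-d}(-))$. By (F3), every homomorphism $\sigma''\to E(I')$ therefore has the form $E(h)\circ\iota$ with $h\in\End(I')=H'_m$. So the image of $\cT(\sigma,\iota)$ generates $\mathcal C$ over $H'_m$.

Finally, consider the product for $(\delta,\delta')=(\Pi,\Pi')$. The map $\theta\mu$ is the surjection $\cB_{1,1}\to(\nu^{1/2}\Pi\otimes\Pi')_{G_d}$ in the first variable, followed by the map induced by the open cell. Its image contains that of $\cT(\sigma,\iota)$.
\end{proof}

\begin{corollary}\label{cor:tf}
The $\cA$-module $\cB_{n,m}$ is finitely generated and torsion free of rank one.
\end{corollary}

\begin{proof}
We prove by induction on $n$ that this holds, and that $\cB_{n,m}$ has a finite filtration with quotients of the form $\cA/\fp_\gamma$. The module $\cB_{0,m}$ is free of rank one by Lemmas \ref{lem:boundary}(ii) and \ref{lem:rankone}. For $n\geq1$, the map $\mu$ in Proposition \ref{prop:exact} is injective, because its source is torsion free and it is bijective over the fraction field. This gives the filtration. So every associated prime of $\cB_{n,m}$ is some $\fp_\gamma$. At each $\fp_\gamma$ the module is free of rank one, by Lemmas \ref{lem:rankone} and \ref{lem:local}. Hence $0$ is the only associated prime.
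\end{proof}

\subsection{Identification with the branching ideals}
The ring $\cA$ is factorial, so the reflexive hull of $\cB_{n,m}$ is free of rank one. Choosing a generator identifies $\cB_{n,m}$ with an ideal $J_{n,m}\subset\cA_{n,m}$, which is independent of the choice. The hull is the intersection of the localizations at the height one primes of the central subring $\Sym_n\otimes\Sym'_m$. Therefore $H_n\otimes H'_m$ acts on it.

\begin{proposition}\label{prop:ideal}
The $J_{n,m}$ are branching ideals, and $H_n$ and $H'_m$ act on $\cA_{n,m}$ with images $\cH_n$ and $\cH'_m$.
\end{proposition}

\begin{proof}
\emph{Step 1: the product.} On reflexive hulls, $\mu:\cT(x)\otimes\cT(y)\to\cT(xy)$ is multiplication by a non-zero Laurent polynomial. Let $\eta(x,y)$ be its ratio to the extra factor in \eqref{eq:star}, taken modulo units. We claim that $\eta=1$.

Call $x$ \emph{elementary} if it is $(\Pi,\kappa)$, $(\kappa,\Pi')$ or $(\kappa,\kappa')$. For $x=(\Pi,\kappa)$, Proposition \ref{prop:exact} shows that $\operatorname{coker}\mu$ has length one at each prime $(z_1-uw_j)$ and vanishes at the other primes of height one. So $\eta(x,y)=1$. The second case is the mirror image, and in the third $\mu$ is bijective. Both products are associative, so
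\[
\eta(x,y)\,\eta(xy,y')=\eta(y,y')\,\eta(x,yy').
\]
Thus $\eta(xy,y')=\eta(y,y')$ for elementary $x$. In particular $\eta(y,y')=1$ when $y$ is a product of elementary data. For arbitrary $y$ and large $x=(\kappa,\kappa')$, the datum $xy$ becomes such a product after moving auxiliary characters. This proves the claim. So $\mu$ is $*$ up to units, and (J2) follows from Lemma \ref{lem:rankone}.

\emph{Step 2: the Hecke operators.} By \eqref{eq:phi}, $\varphi_i$ acts on $\cA$ as $hs_i$, where $h\,s_i(h)=(z_i-t_0z_{i+1})(z_{i+1}-t_0z_i)$. Hence $h$ is $z_i-t'z_{i+1}$ times a monomial in $z_i/z_{i+1}$, for some $t'\in\{t,t^{-1}\}$. By the definition of $\varphi_i$, the element $S_i$ acts as $S_i(1)-h\partial_i$, and $S_i(1)$ involves only $z_i$ and $z_{i+1}$. So $S_i$ and the $z_k^{\pm1}$ generate the same algebra of operators as $(z_i-t'z_{i+1})\partial_i$ and the $z_k^{\pm1}$.

It remains to prove $t'=t$. A product $\mu$ commutes with each $S_i$ belonging to one of its factors, and by Step 1 it multiplies by a unit times an $s_i$-invariant polynomial. Hence, for all $i,n,m$, the constant $t'$ equals the one for $\cB_{2,0}$, and we may compute it in $\cB_{2,1}$. By Proposition \ref{prop:exact} and Step 1,
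\[
J_{2,1}=\cA_{1,0}*\cA_{1,1}+\cA_{1,1}*\cA_{1,0}=(z_1-uw_1,\ w_1-uz_2).
\]
This ideal contains $(z_1-t'z_2)\partial_1(z_1-uw_1)=z_1-t'z_2$. Therefore $t'=u^2=t$.

The mirror symmetry gives the assertion for $H'_m$. This proves (J1), and (J3) now follows from Proposition \ref{prop:exact} and its mirror image.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(B)]
Let $\rho\in\Lambda$. Then $\pi_\Lambda$ and $\pi'^\vee_\Lambda$ are quotients of some $\Pi^{\times n}$ and $\Pi'^{\times m}$. Choose simple submodules $L$ and $L'$ of the finite dimensional right Hecke modules $\Hom(\Pi^{\times n},\pi_\Lambda)$ and $\Hom(\Pi'^{\times m},\pi'^\vee_\Lambda)$. By right exactness, the natural map
\[
(L\otimes L')\otimes_{H_n\otimes H'_m}\cB_{n,m}\longrightarrow\cT(\pi_\Lambda\times\kappa,\kappa'\times\pi'^\vee_\Lambda)
\]
is surjective. The dual of its source is $\Hom_{H_n\otimes H'_m}(J_{n,m},L^*\otimes L'^*)$. If this is non-zero, the action on $L^*\otimes L'^*$ factors through $\cH_n\otimes\cH'_m$ by Proposition \ref{prop:ideal}. Theorem \ref{thm:hecke} then bounds the dimension by one.
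\end{proof}

\section{Stable lines}\label{sec:stable}
Let $\rho$ be stable, so that $t=1$. We say that two representations of equal degree \emph{have no poles} if all their zeta series are Laurent polynomials in $X$. Since $\Wh$ is exact, this property passes in each variable to subquotients, direct sums and increasing unions.

\begin{lemma}\label{lem:nopoles}
Let $(I,I')$ be a datum of degree $N$, and let $0\le r\le N$. Then $r_{r,N-r}(I)$ and $r_{r,N-r}(I')$, regarded as representations of $G_{N-r}$, have no poles.
\end{lemma}

\begin{proof}
First let $r=0$. Put $A=\cA[X^{\pm1}]$ and $M=\cT(I_X,I')$. The twist by $X$ replaces $z_i$ by $X^fz_i$ and twists the auxiliary characters by an unramified character. The latter does not affect the proofs of Lemmas \ref{lem:rankone} and \ref{lem:local}. So these lemmas apply to $M$ once we rename $X^fz_i$ as $z_i$.

The source of $\epsilon$ is free of rank one over $A$, and $\epsilon$ is injective. By \eqref{eq:BZ}, the Leibniz rule, the geometric lemma and \eqref{eq:pair}, its cokernel is filtered by quotients of the $A/\fp_\gamma A$, one for each non-empty matching $\gamma$. Let $\fp$ be a prime of height one. The cokernel vanishes at $\fp$ unless $\fp=(z_i-uw_j)$, and there it has length at most one. In that case $M_\fp$ has non-zero torsion, by Lemmas \ref{lem:rankone} and \ref{lem:local}. So at every $\fp$ the module $M_\fp$ is the sum of its torsion and the image of $\epsilon$.

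The $A$-linear map $\zeta:M\to\cA((X))$ kills torsion, and $\zeta\epsilon$ is the inclusion of $A$. Since $\operatorname{coker}\epsilon$ is torsion, $\zeta$ takes values in the fraction field of $A$. By the previous paragraph these values lie in $\bigcap_\fp A_\fp=A$.

For general $r$, the geometric lemma filters $r_{r,N-r}(I)$ by representations $I_1\boxtimes I_2$, where $I_1$ and $I_2$ are products of complementary sets of factors of $I$. These pieces are torsion free over $\cA$ and have distinct central characters with values in $\cA^\times$. So the filtration splits over the fraction field $K$ of $\cA$, and $r_{r,N-r}(I)$ embeds in $\bigoplus(I_1\boxtimes I_2)\otimes_{\cA}K$. As a representation of $G_{N-r}$, this is an increasing union of direct sums of copies of the $I_2$. The same holds for $I'$, and the case $r=0$ applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(C)]
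Let $\Lambda=\{\rho\}$, and put $\tau=\pi_\Lambda\times\kappa$ and $\tau'=\kappa'\times\pi'^\vee_\Lambda$, of common degree $N$. In the Leibniz filtration of $\tau^{[r]}\otimes\tau'^{[r]}$, the central subgroup $O^1$ acts non-trivially on every piece which retains an auxiliary character. Hence
\[
B_r(\tau,\tau')^*\cong\Hom_{G_r}\bigl(\nu^{1/2}\pi_\Lambda^{[r]},{}^{[r]}\pi'_\Lambda\bigr).
\]
By \eqref{eq:BZ}, the left side of (C) is at most the right side. It remains to embed $\bigoplus_rB_r(\tau,\tau')^*$ in $\cT(\tau,\tau')^*$.

\emph{Construction.} Let $\phi\in B_r(\tau,\tau')^*$ and $P=P_{r,N-r}$. Write $\bar v$ for the image of a vector in the Jacquet module $r_{r,N-r}$. In the row model, let $\bar\Phi$ be the restriction of $\Phi$ to the rows whose first $r$ entries vanish. The representations $\tau,\tau'$ are quotients of the two members of a datum. By Lemma \ref{lem:nopoles}, we may therefore evaluate the zeta series for $G_{N-r}$ at $X=1$, obtaining
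\[
\zeta_1(\bar v,\bar v',\bar\Phi)\in\tau^{[r]}\otimes\tau'^{[r]}.
\]
The map $\zeta_1$ is invariant under $G_{N-r}$ and commutes with $G_r$. So the linear form $\phi(\zeta_1(\bar v,\bar v',\bar\Phi))$ on $\tau\otimes\tau'\otimes\omega_N$ transforms under $P$ by the modulus character of $P$. Thus
\[
Z_\phi(v,v',\Phi)=\int_{P\backslash G_N}\phi\bigl(\zeta_1(\overline{gv},\overline{gv'},\overline{g\Phi})\bigr)\,dg
\]
defines an element of $\cT(\tau,\tau')^*$. For $r=N$ it is $\phi(v\otimes v')\Phi(0)$.

For $r<N$, let $W^r_v(g)$ be the image of $gv$ in $\tau^{[r]}$, and put $Q_r=G_rU_N$. Integration in stages gives
\begin{equation}\label{eq:unfold}
Z_\phi(v,v',\Phi)=\int_{Q_r\backslash G_N}\phi\bigl(W^r_v(g)\otimes W^r_{v'}(g)\bigr)\,\Phi(\mathbf eg)\,\nu(g)^{1/2}\,dg
\end{equation}
whenever the integrand has compact support modulo $Q_r$.

\emph{Independence.} Let $M_N$ be the mirabolic subgroup, that is, the stabilizer of $\mathbf e$. The Bernstein--Zelevinsky filtration $0=\tau_{-1}\subset\tau_0\subset\dots\subset\tau_{N-1}=\tau$ has the property that $v\mapsto W^r_v|_{M_N}$ identifies $\tau_r/\tau_{r-1}$ with the normalized compact induction of $\tau^{[r]}\otimes\psi$ from $Q_r$ to $M_N$.

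Let $(\phi_s)\in\bigoplus_sB_s(\tau,\tau')^*$ be non-zero, and let $r$ be minimal with $\phi_r\ne0$. If $r=N$, then $\sum_sZ_{\phi_s}\ne0$. Otherwise choose $x\in\tau^{[r]}$ and $v'\in\tau'$ with $\phi_r(x\otimes W^r_{v'}(1))\ne0$. For a sufficiently small congruence subgroup $K_1$ of $M_N$ fixing $v'$, there is $v\in\tau_r$ such that $W^r_v|_{M_N}$ is supported on $Q_rK_1$ and equals $x$ on $K_1$. Let $K_0$ be a principal congruence subgroup of $G_N$ fixing $v$ and $v'$, and let $\Phi$ be the characteristic function of $\mathbf eK_0$.

For $r<s<N$ the function $W_v^s$ vanishes on $M_NK_0$, so $Z_{\phi_s}(v,v',\Phi)=0$ by \eqref{eq:unfold}. The same is true for $s=N$, since $\Phi(0)=0$. For $s=r$, the integral \eqref{eq:unfold} equals $\phi_r(x\otimes W^r_{v'}(1))$ times the volume of one orbit of the open pro-$p$ group $K_1K_0$. This is non-zero in $R$. Hence $\sum_sZ_{\phi_s}\ne0$.
\end{proof}

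\begin{proof}[Proof of Theorem \ref{thm:one}]
On each stable line, one of $\pi_\Lambda,\pi'_\Lambda$ has degree zero. Only the term $r=0$ then occurs in (C), and it is at most one by the uniqueness of Whittaker functionals. Now apply (A) and (B).
\end{proof}

\section{Explicit branching laws}\label{sec:examples}
\subsection{Partitions}
Let $\rho$ be stable and $a<\ell$. Since $t=1$, the elements $S_i$ of (F1) define an action of $\mathfrak S_a$ on $\rho^{\times a}=\Pi^{\times a}/(z_1-1,\dots,z_a-1)$. Replacing all $S_i$ by $-S_i$ if necessary, we may assume that $\mathfrak S_a$ acts on the one dimensional space $\Wh(\rho^{\times a})$ by the sign character. The algebra $R[\mathfrak S_a]$ is semisimple, with simple modules $V_\lambda$. Put
\[
\pi(\rho,\lambda)=\Hom_{\mathfrak S_a}(V_\lambda,\rho^{\times a}).
\]

\begin{lemma}\label{lem:pieri}
The $\pi(\rho,\lambda)$ with $|\lambda|=a$ are the distinct irreducible representations with cuspidal support $a$ copies of $\rho$. Only $\pi(\rho,(1^a))$ is generic. Moreover,
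\[
\bigoplus_{r\geq0}\pi(\rho,\lambda)^{[r]}\cong\bigoplus_{\lambda/\alpha\text{ a vertical strip}}\pi(\rho,\alpha).
\]
The labelling is compatible with twists and contragredients.
\end{lemma}

\begin{proof}
By the last assertion of (F1), applied to modules on which all $z_i$ act by $1$, no $\pi(\rho,\lambda)$ is zero. The geometric lemma gives $\dim\End(\rho^{\times a})\le a!$, so $\End(\rho^{\times a})=R[\mathfrak S_a]$. It follows that every non-zero map $\pi(\rho,\lambda)\to\rho^{\times a}$ is injective. An irreducible quotient of $\pi(\rho,\lambda)$ embeds in $\rho^{\times a}$, so $\pi(\rho,\lambda)$ is irreducible. The first two assertions follow.

By construction, $\pi(\rho,\alpha)\times\pi(\rho,\beta)=\bigoplus_\lambda c^\lambda_{\alpha\beta}\,\pi(\rho,\lambda)$, with the Littlewood--Richardson coefficients. Frobenius reciprocity gives a surjection
\[
r_{kd,(a-k)d}\,\pi(\rho,\lambda)\longrightarrow\bigoplus_{|\alpha|=k,\ \beta}c^\lambda_{\alpha\beta}\,\pi(\rho,\alpha)\boxtimes\pi(\rho,\beta).
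\]
The Jacquet module of $\pi(\rho,\lambda)$ for $G_d^a$ has length at least $\dim V_\lambda$. Equality holds, because that of $\rho^{\times a}$ has length $a!$. So the kernel of the surjection has zero Jacquet module for $G_d^a$. By \S\ref{sec:modular}, for $j<\ell$ every irreducible subquotient of $\rho^{\times j}$ has cuspidal support $j$ copies of $\rho$. Hence the kernel is zero. Taking $\Wh$ of the second factor and using Pieri's rule gives the derivatives.

In the Grothendieck ring, $\pi(\rho,\lambda)$ is the Jacobi--Trudi determinant in the generic representations $\pi(\rho,(1^k))$. This proves the last assertion.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:part}]
Combine Lemma \ref{lem:pieri} with Theorem \ref{thm:main}(C), whose proof is valid in all degrees. If $q\equiv1\bmod\ell$ and $\ell>n+1$, then every line is stable and all multiplicities in the two cuspidal supports are less than $\ell$.
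\end{proof}

\subsection{Generic pairs}
\begin{proof}[Proof of Corollaries \ref{cor:generic} and \ref{cor:banal}]
If $\pi$ and $\pi'$ are generic, so are all $\pi_\Lambda$ and $\pi'_\Lambda$. Put $\tau=\pi_\Lambda\times\kappa$ and $\tau'=\kappa'\times\pi'^\vee_\Lambda$. The $R[X^{\pm1}]$-module $\cT(\tau_X,\tau')$ is finitely generated by \eqref{eq:BZ}, and it has positive rank because $\zeta\epsilon\ne0$. So its fibre at $X=1$ is non-zero. By (B), every non-stable line contributes exactly one.

Let $\rho$ be stable. For $a\ge\ell$, the generic subquotient of $\rho^{\times a}$ is a subquotient of $\rho_1\times\rho^{\times(a-\ell)}$, where $\rho_1$ is the cuspidal subquotient of $\rho^{\times\ell}$. It therefore has zero Jacquet module for $G_d^a$. Thus $\pi_\Lambda=\pi(\rho,(1^a))$ and $\pi'_\Lambda=\pi(\nu^{1/2}\rho,(1^b))$ with $a,b<\ell$. By Corollary \ref{cor:part}, the line contributes $1+\min(a,b)$. This proves the formula in Corollary \ref{cor:generic}.

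If a stable $\rho$ has degree $d$, comparing central characters gives $q^d=1$ in $R$. So if $|\GL_n(\mathbb F_q)|\ne0$ in $R$, the cuspidal support of any $\pi'$ contains no stable representation, and Theorem \ref{thm:one} applies.

Conversely, suppose $q^e=1$ in $R$ with $1\le e\le n$. A cuspidal representation of $G_e$ of level zero has $f=e$, so it is stable. Let $\rho_1,\dots,\rho_k$ be distinct unramified twists of it, where $k=\lfloor n/e\rfloor\ge1$. Take
\[
\pi=\rho_1\times\dots\times\rho_k\times\kappa,\qquad\pi'=\nu^{1/2}\rho_1\times\dots\times\nu^{1/2}\rho_k\times\kappa'
\]
of degrees $n+1$ and $n$. Both are irreducible and generic, and $\dim\Hom_{G_n}(\pi,\pi')=2^k$. This completes the proof of both corollaries.
\end{proof}

\end{document}
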